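\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\M}{\mathcal M}

\title{Distance-regular graphs with $a_1$ or $c_2$ at least\\ a fixed fraction of the valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $\varepsilon>0$. We classify, up to finitely many exceptions, the distance-regular graphs with valency $k\geq3$ and diameter at least three in which two distinct vertices have at least $\varepsilon k$ common neighbors. The main step is a classification, again up to finitely many exceptions, of those with smallest eigenvalue at least a fixed number $-m$. This proves the conjectures made by Koolen and Bang in 2010 on geometric distance-regular graphs.

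\bigskip\noindent
{\bf Key Words: distance-regular graphs; geometric graphs; smallest eigenvalue}\\
{\bf 2020 Mathematics Subject Classification: 05E30}
\end{abstract}

\section{Introduction}

This paper concerns distance-regular graphs $\Gamma$ with valency $k$ and diameter $D\geq3$ in which $a_1$ or $c_2$ is at least $\varepsilon k$. Here $a_1$ and $c_2$ count the common neighbors of two vertices at distance one and two, and $\varepsilon$ is any fixed positive number.

Koolen and Park \cite{kp} proved that $a_1\geq\frac12k-1$ holds only for polygons, line graphs of Moore graphs, flag graphs of generalized polygons, Taylor graphs, the Johnson graph $J(7,3)$ and the halved $7$-cube. They later dealt with $c_2\geq\varepsilon k$ for every $\varepsilon$ \cite{kp2}. For $a_1$, there are partial results near $\frac13k$: on graphs without $4$-claws \cite{yam,bang,bgk}, and on non-geometric graphs with smallest eigenvalue at least $-3$ \cite{kylcm}.

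In Theorem~\ref{main} we treat every $\varepsilon$. We show that if $\max\{a_1,c_2\}\geq\varepsilon k$ and $k$ is large in terms of $\varepsilon$, then $\Gamma$ is imprimitive with $D=3$, or bipartite and antipodal with $D=4$, or one of the following:
\begin{enumerate}
\item[(1)] a Hamming, Johnson, Grassmann or bilinear forms graph;
\item[(2)] the flag graph of a generalized $D$-gon of order $(s,s)$;
\item[(3)] the intersection graph of the maximal cliques of a strongly regular graph with $\lambda=3$ and $\mu=1$, with intersection array $\{5s,4s,4(s-4);1,1,25\}$.
\end{enumerate}

The essential case is that of a bounded smallest eigenvalue. For diameter two this is the subject of a theorem of Neumaier \cite{neu}. For $D\geq3$, Koolen and Bang \cite{kb} reduced it to geometric graphs. They conjectured that, for fixed smallest eigenvalue $-m$, all but finitely many geometric graphs with $D\geq3$ and $c_2\geq2$ are in (1) \cite[Conjecture 7.4]{kb}. They also conjectured that, for $k\geq3$ and any $c_2$, the diameter is bounded in terms of $m$ (see \cite[Section 5.3]{kcy}). The closest work on the first conjecture known to us is by Lv and Koolen \cite{lk2}, who characterize the Johnson and Grassmann graphs among geometric graphs and restrict the other cases, and by Kivva \cite{kiv}, who characterizes Johnson and Hamming graphs under extra spectral hypotheses.

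In Theorem~\ref{two} we prove the first conjecture. In Theorem~\ref{one} we classify the geometric graphs with $c_2=1$, fixed $m\geq3$ and large valency. Together these show that only (1)--(3) occur when the smallest eigenvalue is at least $-m$ and $k$ is large (Theorem~\ref{eig}), and the second conjecture follows (Corollary~\ref{diam}).

Two things are left open. We do not list the finitely many exceptions, as is done in \cite{kp} for $a_1\geq\frac12k-1$. And we do not know whether any graph as in (3) exists; see Remark 2.

\section{Definitions and preliminaries}

Our notation is that of \cite{bcn}. Let $\Gamma$ be a distance-regular graph with $v$ vertices, diameter $D\geq3$, intersection numbers $a_i,b_i,c_i$, and distinct eigenvalues $k=\theta_0>\dots>\theta_D$. Distances between sets of vertices are minimum distances, and $\Gamma_i(X)$ is the set of vertices at distance $i$ from $X$. We write $k_i=|\Gamma_i(x)|$, $A_i$ for the distance-$i$ matrix, and $A=A_1$.

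The {\em standard sequence} $u(\theta)=(u_i)$ of an eigenvalue $\theta$ is given by $u_0=1$ and
\begin{equation}\label{rec}
c_iu_{i-1}+a_iu_i+b_iu_{i+1}=\theta u_i\qquad(0\leq i\leq D).
\end{equation}
The following facts are in \cite[Chapters 2 and 4]{bcn}. The eigenvalues of $A_i$ are the numbers $k_iu_i(\theta)$. The matrix $\sum u_iA_i$ is a positive multiple of the primitive idempotent of $\theta$, so $|u_i|\leq1$. The multiplicity of $\theta$ is
\begin{equation}\label{biggs}
\mult(\theta)=v\Big/\sum_i k_iu_i^2 .
\end{equation}
The standard sequences form an orthogonal basis for the weights $k_i$. The Krein parameter $q^h_{jl}$ is a positive multiple of $\sum_ik_iu_i(\theta_j)u_i(\theta_l)u_i(\theta_h)$ and is non-negative. Hence an entrywise product of standard sequences is a convex combination of standard sequences.

We use two symmetric tridiagonal matrices. The matrix $T_0$, with diagonal entries $a_i$ and $(i,i+1)$-entries $\sqrt{b_ic_{i+1}}$, has eigenvalues $\theta_0,\dots,\theta_D$. The matrix $T$, with diagonal entries $k-b_i-c_{i+1}$ $(0\leq i\leq D-1)$ and $(i-1,i)$-entries $\sqrt{b_ic_i}$, has eigenvalues $\theta_1,\dots,\theta_D$ \cite[p.~130]{bcn}.

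The graph $\Gamma$ is {\em geometric} if its edges are partitioned by a set of cliques of size $1-k/\theta_D$, called {\em lines}. Then $m:=-\theta_D\geq2$ is the number of lines on a vertex. We put $s=k/m$ and $S=s+1$. The vertex-line incidence matrix $N$ satisfies $NN^T=A+mI$. Each line has covering radius $D-1$. A vertex at distance $i$ from a line $L$ has distance $i$ from a constant number $\psi_i$ of vertices of $L$. If $d(x,y)=i$, then the set $[x,y]$ of lines on $x$ at distance $i-1$ from $y$ has a constant size $\tau_i$. With $\tau_0=0$, $\rho_i=m-\tau_i$ and $\sigma_i=S-\psi_i$, we have
\begin{equation}\label{geo}
c_i=\tau_i\psi_{i-1},\qquad b_i=\rho_i\sigma_i,\qquad \psi_iw_i+\sigma_iw_{i+1}=0,
\end{equation}
where $w=u(-m)$; see \cite{bhk} and \cite[Section 4]{kb}. The sequences $\psi_i$ and $\tau_i$ are non-decreasing, $\psi_0=\tau_1=1$, and $\tau_{D-1}<\tau_D=m$.

With $[i]=1+b+\dots+b^{i-1}$, the graph $\Gamma$ has {\em classical parameters} $(D,b,\alpha,\beta)$ if $c_i=[i](1+\alpha[i-1])$ and $b_i=([D]-[i])(\beta-\alpha[i])$.

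We collect the published results that we need.

\begin{theorem}\label{known}
Let $\Gamma$ be a distance-regular graph with diameter $D\geq3$.
\begin{enumerate}
\item[(i)] {\rm(Ivanov, \cite[Theorem 5.9.8]{bcn})} If $2\leq i\leq j<D$ and $(c_{i-1},b_{i-1})\neq(c_i,b_i)=(c_j,b_j)$, then $j\leq2i-1$.
\item[(ii)] {\rm(Terwilliger, \cite[Theorem 5.2.1]{bcn})} If $\Gamma$ has an induced quadrangle, then $c_i-b_i\geq c_{i-1}-b_{i-1}+a_1+2$ for $1\leq i\leq D$.
\item[(iii)] {\rm(\cite[Lemma 4.2, Proposition 4.3]{kb})} If $\Gamma$ is geometric and $c_2\geq2$, then $\Gamma$ has an induced quadrangle and $D<m^2$.
\item[(iv)] {\rm(\cite[Theorems 1.3, 5.3 and Lemma 3.2]{kb})} If $\theta_D\geq-m$ and $k$ is large in terms of $m$, then $\Gamma$ is geometric.
\item[(v)] {\rm(Metsch, \cite[Result 2.1]{met})} Let $m$ be a positive integer with $a_1+1>(2m-1)(c_2-1)$ and $(m+1)(a_1+1)-k>\binom{m+1}2(c_2-1)$. Then the edges of $\Gamma$ can be partitioned into cliques so that each vertex is in at most $m$ of them.
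\item[(vi)] {\rm(Terwilliger, Metsch \cite{met}, Lv and Koolen; see \cite[Theorem 1]{lk1})} If $\Gamma$ has classical parameters $(D,b,\alpha,\beta)$ with $b\geq1$, and $\beta$ is large in terms of $D,b,\alpha$, then $\Gamma$ is a Hamming, Johnson, Grassmann or bilinear forms graph.
\item[(vii)] {\rm(\cite{kp2})} If $c_2\geq\delta k$ and $k$ is large in terms of $\delta>0$, then either $D=3$ and $\Gamma$ is bipartite or antipodal, or $D=4$ and $\Gamma$ is both.
\item[(viii)] {\rm(Bannai, Ito, Damerell, Fuglister, Georgiacodis; see \cite[Section 6.8]{bcn})} If $c_D=1$ and $b_1=\dots=b_{D-1}$, that is, if $\Gamma$ is the collinearity graph of a Moore geometry, then $k=2$.
\item[(ix)] {\rm(\cite{bdkm})} For each $k\geq3$ there are only finitely many $\Gamma$ with valency $k$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lenstra \cite{len}]\label{lenstra}
For a non-zero polynomial in $\mathbb Q[y]$ with at most $l$ terms, the number of non-zero roots of degree at most $d$ over $\mathbb Q$ is bounded by a function of $l$ and $d$.
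\end{theorem}

\section{Geometric distance-regular graphs with large lines}

In Sections 3--5, $\Gamma$ is geometric with $D\geq3$, the integer $m$ is fixed, and $s$ is large in terms of $m$. The symbols $O,\Omega,\Theta,o$ refer to $s\to\infty$, and the implied constants depend only on $m$.

For lines $L$ and $M$, let $n(L,M)$ be the number of vertices of $M$ at distance $d(L,M)$ from $L$. For $1\leq i\leq D-1$, let $\M_i(L)$ be the set of lines meeting both $\Gamma_{i-1}(L)$ and $\Gamma_i(L)$. For $x\in\Gamma_i(L)$, let $f(x,L)$ be the number of lines of $\M_i(L)$ on $x$.

\begin{lemma}\label{count}
Let $L$ be a line and $1\leq i\leq D-1$. Below, sums are over the lines $M\in\M_i(L)$ on $x$.
\begin{enumerate}
\item[(i)] $n(L,M)=n(M,L)$ for all $M$, and $\psi_{i-1}\leq n(L,M)\leq\psi_i$ for $M\in\M_i(L)$.
\item[(ii)] If $x\in\Gamma_i(L)$, then $\tau_i\leq f(x,L)\leq\tau_{i+1}$ and $\sum n(L,M)=\tau_i\psi_i$.
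\item[(iii)] If $x\in\Gamma_{i-1}(L)$, then $\sum(S-n(L,M))=\rho_i\sigma_{i-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $d(L,M)=l$, the number of pairs in $L\times M$ at distance $l$ equals both $\psi_ln(L,M)$ and $\psi_ln(M,L)$. So for $M\in\M_i(L)$, the line $L$ has vertices $y,y'$ at distances $i-1$ and $i$ from $M$. The set $M\cap\Gamma_{i-1}(L)$ contains $M\cap\Gamma_{i-1}(y)$ and is contained in $M\cap\Gamma_i(y')$.

(ii) Take $y,y'\in L$ at distances $i$ and $i+1$ from $x$. The lines counted by $f(x,L)$ include $[x,y]$ and belong to $[x,y']$. The sum counts the neighbors $x'$ of $x$ in $\Gamma_{i-1}(L)$. There are $\psi_ic_i$ pairs $(x',z)$ with $x'\sim x$, $z\in L$ and $d(x',z)=i-1$, and each such $x'$ occurs $\psi_{i-1}$ times. Now use (\ref{geo}).

(iii) The sum counts the neighbors $x'$ of $x$ in $\Gamma_i(L)$. There are $\sigma_{i-1}b_i$ pairs $(x',z)$ with $x'\sim x$, $z\in L$ and $d(x',z)=i+1$, and each such $x'$ occurs $\sigma_i$ times.
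\end{proof}

For $i=1$ we have $n(L,M)=1$, so $f(x,L)=\psi_1\leq m$. Put $r=\max\{i: c_i=1\}$, and note that $r\leq D-1$.

\begin{lemma}\label{convex}
We have $\sigma_i\geq(S-m)/m^2$ for $0\leq i\leq D-1$, and $D\leq8^mr$.
\end{lemma}
\begin{proof}
Fix $L$, and let $f_i$ be the average of $f(x,L)$ over $\Gamma_i(L)$, so that $\tau_i\leq f_i\leq\tau_{i+1}$. Let $2\leq i\leq D-1$. Write $n=n(L,M)$ and sum over all $M\in\M_i(L)$. Then
\[
X:=\sum n\leq(m-f_{i-1})|\Gamma_{i-1}(L)|,\qquad Y:=\sum(S-n)=f_i|\Gamma_i(L)|,
\]
and by Lemma~\ref{count},
\[
E:=\sum n(S-n)=\rho_i\sigma_{i-1}|\Gamma_{i-1}(L)|=\tau_i\psi_i|\Gamma_i(L)|.
\]
The Cauchy--Schwarz inequality gives $|\M_i(L)|E\leq XY$. As $X+Y=S|\M_i(L)|$, this says $E/X+E/Y\leq S$. Hence
\begin{equation}\label{cs}
\frac{\rho_i\sigma_{i-1}}{m-f_{i-1}}+\frac{\tau_i\psi_i}{f_i}\leq S .
\end{equation}
Put $\delta_i=Sf_i-m\psi_i$. Then (\ref{cs}) reads $\tau_i\delta_i/f_i\geq\rho_i\delta_{i-1}/(m-f_{i-1})$, and $\delta_1=\psi_1(S-m)>0$. By induction, $\delta_i>0$ and $\delta_i/\rho_i\geq\delta_{i-1}/\rho_{i-1}$. So $m\sigma_i\geq\delta_i\geq(S-m)/m$ for $i\geq1$, and the case $i=0$ is trivial.

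If $\tau_{i-1}=\tau_i=\tau_{i+1}$, then $f_{i-1}=f_i=\tau_i$, and (\ref{cs}) gives $\psi_i=\psi_{i-1}$. So by (\ref{geo}), each value of $\tau_i$ accounts for at most three values of $(c_i,b_i)$. Thus the pairs $(c_i,b_i)$ with $1\leq i<D$ form at most $3m$ constant runs. The first run ends at an index at most $r$, and Theorem~\ref{known}(i) gives $D\leq2^{3m-1}(r+1)\leq8^mr$.
\end{proof}

Let $g$ be the least index with $\psi_g\geq S/m$, and put $g=D$ if there is none. As $\psi_1\leq m$, we have $g\geq2$.

\begin{lemma}\label{gap}
Let $1\leq i<g$. Then $\psi_i\leq\tau_{i+1}$. Moreover, if $d(x,L)=i-1$, then $[x,y]$ is the same set for all $y\in L\cap\Gamma_i(x)$.
\end{lemma}
\begin{proof}
Suppose that $x$ is on $e$ lines of $\M_i(L)$. By Lemma~\ref{count}, $\rho_i\sigma_{i-1}$ is a sum of $e$ terms lying between $\sigma_i$ and $\sigma_{i-1}$. So $e\geq\rho_i$. If $e>\rho_i$, then $(\rho_i+1)(S-\psi_i)\leq\rho_iS$, contrary to $\psi_i<S/m$. So $e=\rho_i$, and all terms equal $\sigma_{i-1}$.

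Each of the other $\tau_i$ lines $M$ on $x$ has $d(L,M)=i-2$, or has $d(L,M)=i-1$ and $n(M,L)=n(L,M)=S$. In both cases $M$ is within distance $i-1$ of every $y\in L$. So these lines form $[x,y]$ for each $y\in L\cap\Gamma_i(x)$.

We have also shown that $n(L,M)=\psi_{i-1}$ for all $M\in\M_i(L)$. So Lemma~\ref{count}(ii) gives $\tau_i\psi_i\leq\tau_{i+1}\psi_{i-1}$, and $\psi_i\leq\tau_{i+1}$ follows by induction.
\end{proof}

By (\ref{geo}), it follows that for $0\leq i<g$,
\begin{equation}\label{est}
\psi_i\leq m,\qquad c_{i+1}\leq m^2,\qquad|a_i-\tau_is|\leq m^2,\qquad|b_i-\rho_is|\leq m^2 .
\end{equation}

\section{Geometric distance-regular graphs with $c_2\geq2$}

Assume that $c_2\geq2$. By Theorem~\ref{known}(iii), $D<m^2$. As $a_1\geq s-1$, Theorem~\ref{known}(ii) and (\ref{est}) give
\begin{equation}\label{strict}
\tau_0<\tau_1<\dots<\tau_{g-1},\qquad k_i=\Theta(s^i)\quad(0\leq i\leq g).
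\end{equation}

\subsection{Bounding the numbers $\psi_i$}

The set in the next lemma is an approximate version of the sub-near polygons of Brouwer and Wilbrink \cite{bw}.

\begin{lemma}\label{H}
Let $j=g-1$. There is a set $H$ of $\Theta(s^j)$ vertices, pairwise at distance at most $j$, whose characteristic vector $h$ satisfies $\|(A-\tau_jsI)h\|^2=O(s^{j+1})$.
\end{lemma}
\begin{proof}
We first make an observation. Let $Y$ be a set of vertices, each of which is on $\tau_j$ lines having at least $S/2$ vertices in $Y$. Then from any $y_0\in Y$, we reach $\Omega(s^j)$ vertices of $Y$ by $j$ steps in $Y$ along such lines. Indeed, suppose $y_i\in Y$ has distance $i<j$ from $y_0$. As $\tau_i<\tau_j$, one of these lines on $y_i$ is not in $[y_i,y_0]$, and it has at least $S/2-m$ vertices in $Y\cap\Gamma_{i+1}(y_0)$. Each endpoint is reached at most $c_1\cdots c_j=O(1)$ times.

Fix a vertex $x$. Join two vertices of $\Gamma_j(x)$ if they are on a line at distance $j-1$ from $x$, and let $H$ be a component of the resulting graph. By the observation, every ball of radius $j$ in this component has $\Omega(s^j)$ vertices. As $k_j=O(s^j)$, we get $|H|=\Theta(s^j)$, and the component has diameter $O(1)$.

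Let $z_0,\dots,z_\ell$ be a path in the component with $\ell=O(1)$, and let $K_a$ be the line on $z_{a-1}$ and $z_a$. Let $Y$ be the set of vertices at distance $j$ from every $z_a$ and at distance $j-1$ from every $K_a$. Then $x\in Y$. For $y\in Y$, Lemma~\ref{gap} gives $[y,z_0]=\dots=[y,z_\ell]$. Let $M$ be one of these $\tau_j$ lines. All but at most $(\ell+1)m$ vertices $y'\in M$ have distance $j$ from every $z_a$. For such $y'$, Lemma~\ref{gap} gives $[z_a,y']=[z_a,y]\ni K_a$, so $y'\in Y$. By the observation, $|Y|=\Omega(s^j)$.

Suppose that $d(z_0,z_\ell)>j$. Then every walk of length $j$ from $z_0$ to $Y$ contains a step from $\Gamma_{j+1}(z_\ell)$ to $\Gamma_j(z_\ell)$. So $|Y|\leq jc_{j+1}k^{j-1}=O(s^{j-1})$, a contradiction. Hence all distances in $H$ are at most $j$.

A line meeting $H$ either has distance $j$ from $x$ and at most $m$ vertices in $H$, or has $\sigma_{j-1}$ vertices in $H$ and the rest in $\Gamma_{j-1}(x)$. So $(Ah)_y$ is $\tau_js+O(1)$ for $y\in H$, at most $k$ for $y\in\Gamma_{j-1}(x)$, and at most $m^2$ otherwise. The entries of $Ah$ sum to $k|H|$. Therefore
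\[
\|(A-\tau_jsI)h\|^2\leq O(|H|)+k_{j-1}k^2+m^2k|H|=O(s^{j+1}).\qedhere
\]
\end{proof}

\begin{proposition}\label{gD}
We have $g=D$.
\end{proposition}
\begin{proof}
Suppose that $g<D$, and put $j=g-1$. By Lemma~\ref{count}, there are lines $L$ and $M\in\M_g(L)$ such that $n=n(L,M)$ satisfies $S/m^2\leq n\leq\psi_g$. By Lemma~\ref{convex}, $S-n\geq\sigma_g=\Omega(s)$.

Let $\phi$ be the vector with entry $1/n$ on $L\cap\Gamma_j(M)$, entry $-1/(S-n)$ on the rest of $L$, and entry $0$ elsewhere. Define $\phi'$ in the same way with $L$ and $M$ exchanged. In $L\times M$ there are $n\psi_j$ pairs at distance $j$, on which $\phi$ and $\phi'$ are both positive, and $(S-n)\sigma_g$ pairs at distance $g+1$, on which both are negative. All other pairs have distance $g$. Let $u$ be any standard sequence and $G=\sum u_iA_i$. As the entries of $\phi$ and of $\phi'$ sum to zero,
\begin{align*}
\phi^TG\phi=\phi'^TG\phi'&=(1-u_1)\Big(\frac1n+\frac1{S-n}\Big)=O(1/s),\\
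\phi^TG\phi'&=\frac{\psi_j}n(u_j-u_g)+\frac{\sigma_g}{S-n}(u_{g+1}-u_g).
\end{align*}
Since $G$ is positive semidefinite and $\psi_j\leq m$, we obtain $u_g-u_{g+1}=O(1/s)$. So the matrix $B=A_g/k_g-A_{g+1}/k_{g+1}$ has operator norm $O(1/s)$.

Take $h$ from Lemma~\ref{H}. Then
\[
|h^TB(A-\tau_jsI)h|=O\big(s^{-1}s^{j/2}s^{(j+1)/2}\big)=O(s^{j-1/2}).
\]
On the other hand, $h^TA_ih=0$ for $i>j$, and $h^TA_jh\geq|H|(|H|-k_0-\dots-k_{j-1})=\Omega(s^{2j})$. Hence
\[
h^TB(A-\tau_jsI)h=\frac{b_j}{k_g}\,h^TA_jh=\Omega(s^j),
\]
a contradiction.
\end{proof}

\subsection{Classification}

We now estimate the multiplicities, as is done for $\theta_1$ in \cite{kiv}, and apply the absolute bound, as is done for diameter two in \cite{neu}.

\begin{theorem}\label{two}
For each $m\geq2$, every geometric distance-regular graph with smallest eigenvalue $-m$, $D\geq3$, $c_2\geq2$ and sufficiently large valency is a Hamming, Johnson, Grassmann or bilinear forms graph. The exceptions have a number of vertices bounded in terms of $m$.
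\end{theorem}
\begin{proof}
As $D<m^2$, the second statement follows from the first. By Proposition~\ref{gD} and (\ref{est}), there are finitely many possibilities for the list consisting of $D$, the $\tau_i$ and the $\psi_i$. Fix a list that occurs for infinitely many $s$. We show that $\tau_i=[i]$ and $\psi_i=1+\alpha[i]$, where $b=\tau_2-1$ and $\alpha=\psi_1-1$. Here $b\geq1$ by (\ref{strict}). Then $\Gamma$ has classical parameters $(D,b,\alpha,s)$ by (\ref{geo}), and Theorem~\ref{known}(vi) finishes the proof.

The matrix $T_0/s$ tends to $\operatorname{diag}(\tau_0,\dots,\tau_D)$, and the $\tau_i$ are distinct. So $\theta_j/s\to\tau_{D-j}$, and (\ref{rec}) gives
\begin{equation}\label{lim}
u_i(\theta_j)\to\prod_{l<i}\frac{\tau_{D-j}-\tau_l}{\rho_l}.
\end{equation}
This limit is positive for $i=D-j$. So (\ref{biggs}) and (\ref{strict}) give $\mult(\theta_j)=O(s^j)$ for all $j$. As $v=\Theta(s^D)$, it follows that $\mult(\theta_D)=\Theta(s^D)$.

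For $j\leq D-2$, the entrywise product of the idempotents of $\theta_1$ and $\theta_j$ has rank at most $\mult(\theta_1)\mult(\theta_j)<\mult(\theta_D)$. Hence $q^D_{1j}=0$, and so $q^j_{1D}=0$. With $u=u(\theta_1)$ and $w=u(-m)$, this means that for some number $a$ the sequence $((u_i-a)w_i)$ is a multiple of $u(\theta_{D-1})$. Write down (\ref{rec}) for this sequence, subtract $u_i-a$ times (\ref{rec}) for $w$, and divide by $w_i$. By (\ref{geo}), the result is
\begin{equation}\label{doob}
-\tau_i\sigma_{i-1}(u_{i-1}-u_i)+\rho_i\psi_i(u_i-u_{i+1})=(\theta_{D-1}+m)(u_i-a).
\end{equation}
Here and below, $0\leq i\leq D$, and terms with a factor $\tau_0$ or $\rho_D$ are omitted.

Define linear maps on $\mathbb R^{D+1}$, not depending on $s$, by
\[
(P\xi)_i=\tau_i(\xi_{i-1}-\xi_i),\quad(Q\xi)_i=\rho_i(\xi_i-\xi_{i+1}),\quad(R\xi)_i=\psi_{i-1}(P\xi)_i+\psi_i(Q\xi)_i .
\]
They vanish on the all-one vector $\mathbf1$. The space $V=\langle\mathbf1,u\rangle$ is invariant under $R-SQ$ by (\ref{rec}), and under $R-SP$ by (\ref{doob}). So it is invariant under $P-Q$. This map is tridiagonal with positive off-diagonal entries, so it has simple eigenvalues and only finitely many invariant subspaces. Thus one space $V$ occurs for infinitely many $s$. It is therefore invariant under each of $P$, $Q$ and $R$, and it is spanned by $\mathbf1$ and $U=\lim u$.

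Put $d_i=U_i-U_{i+1}$. By (\ref{lim}), $U_D=0$, $U_i>0$ for $i<D$, and $QU=\rho_{D-1}U$. In particular $d_i>0$. The vector $PU\in V$ agrees with $\mathbf1-U$ at $i=0,1$, so $PU=\mathbf1-U$. Taking differences of consecutive entries in these two equations gives, for $1\leq i\leq D-1$,
\[
(\tau_{i+1}-1)d_i=\tau_id_{i-1},\qquad(m-\tau_i)d_i=(\tau_{D-1}-\tau_{i-1})d_{i-1}.
\]
The case $i=1$ gives $m=1+b\tau_{D-1}$. If $\tau_i=1+b\tau_{i-1}$, then the second equation gives $d_{i-1}=bd_i$, and the first gives $\tau_{i+1}=1+b\tau_i$. By induction, $\tau_i=[i]$, and then $U_i=[D-i]/[D]$ and $\rho_{D-1}=b^{D-1}$.

Finally, for a sequence $\chi=(\chi_0,\dots,\chi_{D-1})$, let $\chi^*$ be the vector with entries $\chi_{i-1}(1-U_i)+\chi_ib^{D-1}U_i$. Then $\psi^*=RU\in V$. Also $\chi^*\in V$ if $\chi$ is constant. For $\chi_i=[i]$ we have $\chi^*=[D-1](\mathbf1-U)\in V$, because $1-U_i=b^{D-i}[i]/[D]$ and $[i-1]+b^{i-1}[D-i]=[D-1]$. So $\chi^*\in V$ for $\chi_i=\psi_i-1-\alpha[i]$. As $\chi_0=\chi_1=0$, this $\chi^*$ vanishes at $i=0,1$, and hence is zero. Since $U_i>0$ for $i<D$, induction gives $\chi=0$.
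\end{proof}

\section{Geometric distance-regular graphs with $c_2=1$}

Assume that $c_2=1$ and $m\geq3$, and put $t=m-1$. Now $r\geq2$, and neither $r$ nor $D$ is assumed to be bounded.

We have $\tau_i=\psi_{i-1}=1$ for $1\leq i\leq r$. So in the vertex-line incidence graph $\mathcal I$, a vertex is joined by a unique shortest path to each node within distance $2r$. Hence $\mathcal I$ has girth at least $4r+2$. In particular, $n(L,M)=1$ for distinct lines with $d(L,M)<r$, and Lemma~\ref{count}(ii) gives
\begin{equation}\label{f}
f(x,L)=\psi_i\qquad\text{for }x\in\Gamma_i(L),\ 1\leq i\leq r.
\end{equation}
Write $\psi=\psi_r$ and $\tau=\tau_{r+1}$. Then $\psi\leq\tau$, so $g\geq r+1$. Also $\tau\geq2$, since $c_{r+1}>1$.

By (\ref{est}), $k_{i+1}\geq k_i$ for $i<g$. For $i\geq g$ we have $k_{i+1}/k_i\leq k/\psi_g\leq m^2$. So
\begin{equation}\label{v}
v\leq(D+1)m^{2D}k_g .
\end{equation}

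\subsection{The eigenvalues and the diameter}

The next lemma is a form of Terwilliger's tree bound \cite{ter}.

\begin{lemma}\label{tree}
Let $F$ be a positive semidefinite matrix indexed by the vertices, or by the lines. Suppose that for $0\leq i\leq r$, its entry at any two nodes at distance $2i$ in $\mathcal I$ is a constant $F_i$. Suppose also that $F_1\neq F_0$ in the first case, and $F_2\neq F_0$ in the second. Then $\operatorname{rank}F\geq\frac13s^{r/3}$. So for each constant $C$, we have $\operatorname{rank}F>C^D$ when $s$ is large.
\end{lemma}
\begin{proof}
Let $j=\lfloor r/2\rfloor\geq r/3$. A ball of radius $2j$ in $\mathcal I$ is an isometric tree. Root one at a node of the given type. In the first case, form $\lfloor s/2\rfloor$ disjoint pairs of children of each line at depth $2j-1$. In the second case, do this for each line at depth $2j-2$, and then replace each paired node by one of its children.

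We get at least $\lfloor s/2\rfloor s^{j-1}$ pairs $\{y,y'\}$ at depth $2j$, and each node of another pair is equidistant from $y$ and $y'$. Regard $F$ as a Gram matrix. Then the differences of the vectors in each pair are non-zero and mutually orthogonal. The last statement follows from $D\leq8^mr$.
\end{proof}

\begin{lemma}\label{near}
Fix $0<\eta<1$. If $s$ is large, then every eigenvalue $\theta\neq k$ satisfies $|\theta-\tau_is|<\eta s$ for some $i$ with $0\leq i<g$.
\end{lemma}
\begin{proof}
Suppose not. We claim that $|u_{i+1}|\geq\frac\eta{2m}|u_i|$ for $i<g$. This is clear for $i=0$. For $i\geq1$, induction, (\ref{rec}) and (\ref{est}) give
\[
ms|u_{i+1}|\geq(\eta s-m^2)|u_i|-m^2|u_{i-1}|\geq\Big(\eta s-m^2-\frac{2m^3}\eta\Big)|u_i|\geq\frac{\eta s}2|u_i| .
\]
So (\ref{biggs}) and (\ref{v}) give $\mult(\theta)\leq v/(k_gu_g^2)\leq(D+1)(2m^2/\eta)^{2D}$. This contradicts Lemma~\ref{tree} for $F=\sum u_iA_i$.
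\end{proof}

\begin{proposition}\label{short}
We have $g=r+1$ and $D\leq r+2$. If $D=r+2$, then $\tau\sigma_{r+1}=s+o(s)$.
\end{proposition}
\begin{proof}
Suppose that $g\geq r+2$. Then $2\leq\tau\leq t$. By (\ref{est}), row $r+1$ of $T_0-\tau sI$ has norm $O(\sqrt s)$. So $\Gamma$ has an eigenvalue $\theta^*=\tau s+O(\sqrt s)$.

For an eigenvalue $\theta$, put $\xi(\theta)=(\theta-s)/(ts)$. As $\tau_1=\tau_2=1$, (\ref{rec}) and (\ref{est}) give
\[
u_2=\xi u_1+O(1/s),\qquad u_3=\xi^2u_1+O(1/s).
\]
Choose an integer $e=O(1)$ such that $\zeta=((\tau-1)/t)^e$ lies strictly between $0$ and $1/t$. By the Krein conditions, $u_i(\theta^*)^e=\sum_\theta\alpha_\theta u_i(\theta)$ for all $i$, where $\alpha_\theta\geq0$ and $\sum\alpha_\theta=1$. Add these equations for $i=1,2,3$ with coefficients $\zeta^2,-2\zeta,1$. As $\xi(\theta^*)^e=\zeta+o(1)$, we get
\[
\sum_\theta\alpha_\theta u_1(\theta)\,(\xi(\theta)-\zeta)^2=o(1).
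\]
By Lemma~\ref{near}, all the numbers $\xi(\theta)$ are uniformly within $o(1)$ of integer multiples of $1/t$. So $(\xi(\theta)-\zeta)^2=\Omega(1)$. Moreover $u_1(\theta)\geq-1/s$, and $\sum\alpha_\theta u_1(\theta)=(\tau/m)^e+o(1)$. So the sum is $\Omega(1)$, a contradiction. Hence $g=r+1$.

Now Lemma~\ref{near} shows that every eigenvalue of $Z=(T+mI)/s$ is within $o(1)$ of $0$ or $1$. So $Z^2-Z$ has operator norm $o(1)$. Assume that $D>g$, and let $Z'$ be the principal submatrix of $Z$ on the indices $g,\dots,D-1$. Since $Z_{g-1,g}=o(1)$, all entries of $Z'^2-Z'$ are $o(1)$. By (\ref{geo}),
\[
sZ_{ii}=\tau_i\sigma_i+\rho_{i+1}\psi_i,\qquad s^2Z_{i-1,i}^2=\rho_i\sigma_i\tau_i\psi_{i-1}.
\]
By Lemma~\ref{convex}, $Z_{i-1,i}=\Omega(1)$ for $g<i<D$. If $D\geq g+3$, then the $(g,g+2)$-entry of $Z'^2-Z'$ is $\Omega(1)$, which is impossible. If $D=g+2$, then $\det Z'=\tau_g\sigma_g\tau_{g+1}\sigma_{g+1}/s^2=\Omega(1)$. This forces $Z'=I+o(1)$, which is also impossible. So $D=g+1$. The single entry $\tau\sigma_g/s$ of $Z'$ is $\Omega(1)$, and so it is $1+o(1)$.
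\end{proof}

\subsection{Classification}

Let $\Lambda$ be the graph on the lines in which two lines are adjacent if they meet. Its adjacency matrix is $N^TN-SI$ and its valency is $k'=tS$. Distinct lines $L,M$ have distance $d(L,M)+1$ in $\Lambda$. If this distance is $i$, with $1\leq i\leq r$, then by the girth of $\mathcal I$ and (\ref{f}), the numbers of neighbors of $M$ nearer to $L$ and farther from $L$ are
\begin{equation}\label{dual}
c'_i=1\qquad\text{and}\qquad b'_i=s(m-\psi_i).
\end{equation}

\begin{lemma}\label{null}
The graph $\Lambda$ has exactly $D$ distinct eigenvalues.
\end{lemma}
\begin{proof}
As $NN^T=A+mI$, it suffices to show that the orthogonal projection $F$ onto $\ker N$ is zero. We have $F=I-N^Tp(A)N$ for some polynomial $p$. If $L,M$ have distance $i$ in $\Lambda$, with $1\leq i\leq r$, then $L\times M$ has one pair at distance $i-1$ and $s\sigma_i$ pairs at distance $i+1$, and all other pairs have distance $i$. So for $0\leq i\leq r$, the entry $F_{LM}=F_i$ depends only on $i$.

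The equation $NF=0$ and (\ref{f}) give $F_i+tF_{i+1}=0$ for $i<r$, so $F_i=(-1/t)^iF_0$. At least $(st)^r$ lines have distance $r$ from a given line in $\Lambda$. So $F=F^2$ gives $F_0\geq(s/t)^rF_0^2$. By (\ref{v}) and $k_g\leq(ms)^{r+1}$,
\[
\operatorname{rank}F=\frac{vm}SF_0\leq\frac{vm}S\Big(\frac ts\Big)^r\leq C^D
\]
for a constant $C=C(m)$. If $F\neq0$, then $F_2\neq F_0$ because $t\geq2$, and this contradicts Lemma~\ref{tree}.
\end{proof}

In the next proof, we bound the degrees of the eigenvalues by using that their multiplicities are rational. This idea is classical in the study of generalized polygons and Moore graphs \cite[Chapter 6]{bcn}.

\begin{proposition}\label{notplus2}
We have $D=r+1$.
\end{proposition}
\begin{proof}
Suppose that $D=r+2$ for a sequence of graphs with $s\to\infty$. We may assume that $\psi$ and $\tau$ are constant, and we have $\psi\leq\tau<m$. By Lemma~\ref{null} and (\ref{dual}), $\Lambda$ has diameter $r+1$, and the all-one matrix is a polynomial of degree $r+1$ in its adjacency matrix. So the number of shortest paths between two lines at distance $r+1$ in $\Lambda$ is a constant $c$. This number is $\psi\,n(L,M)$. Hence $n(L,M)=n$ is constant on such pairs, and $\Lambda$ is distance-regular with $c'_{r+1}=c=\psi n$.

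Lemma~\ref{count}(ii),(iii) with $i=r+1$, together with (\ref{f}), give
\[
mn=\tau\psi_{r+1},\qquad(m-\psi)(S-n)=(m-\tau)(S-\psi).
\]
By Proposition~\ref{short}, the first equation gives $n/S\to(\tau-1)/m$. The second then gives $m-\psi=\psi(m-\tau)$ in the limit, and so $\psi(S-n)=S-\psi$. Put $p=\psi-1$. As $2\leq\tau<m$, we have $1\leq p<t$. With $q=st$, the intersection array of $\Lambda$ is
\[
\{tS,q,\dots,q,(t-p)s;\ 1,\dots,1,c\},\qquad c=ps+2p+1 .
\]
The number of lines at distance $r+1$ from a line is $t^r(t-p)Ss^r/c$. Modulo $c$ we have $ps\equiv-(2p+1)$ and $pS\equiv-(p+1)$. So $c$ divides $t^r(t-p)(p+1)(2p+1)^r$. As $c\to\infty$, it remains to show that $r$ is bounded.

Let $G_i$ be the sum of the distance polynomials of $\Lambda$ of degree at most $i$. Write its argument as $\theta'=z+t-1$. Then $G_0=1$, $G_1=z+t$, and $G_{i+1}=zG_i-qG_{i-1}$ for $1\leq i<r$. The $r+1$ eigenvalues $\theta'\neq k'$ of $\Lambda$ correspond to the roots of
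\[
\chi=cG_{r+1}=(z+2p)G_r-(t-p)sG_{r-1}.
\]
By (\ref{biggs}) and the Christoffel--Darboux formula, the multiplicity of $\theta'$ is a fixed rational number divided by $(k'-\theta')G_r(z)\chi'(z)$. So this last expression is rational at each root $z$ of $\chi$.

Substitute $z=y+\bar y$, where $\bar y=q/y$. Put $Y(y)=y+2p+ps/y$ and $W(y)=y^r(y+t)Y(y)$. Then
\[
G_i=\frac{y^i(y+t)-\bar y^{\,i}(\bar y+t)}{y-\bar y}\quad(i\leq r),\qquad\chi=\frac{W(y)-W(\bar y)}{y-\bar y}.
\]
Discard the at most five roots $z$ for which $y=\bar y$ or $W(y)W(\bar y)=0$. At each remaining root, $\omega:=W(y)=W(\bar y)$ satisfies
\[
\omega^2=q^r(y+t)(\bar y+t)Y(y)Y(\bar y),\quad G_r=-\frac{(1-p/t)\,\omega}{Y(y)Y(\bar y)},\quad\chi'=\frac{\omega\,(\Phi(y)+\Phi(\bar y))}{(y-\bar y)^2},
\]
where
\[
\Phi(y)=\frac{yW'(y)}{W(y)}=r+\frac y{y+t}+\frac{y^2-ps}{y^2+2py+ps}.
\]
As $k'-\theta'=q+1-z$, it follows that
\[
\Psi(y)=\frac{(q+1-y-\bar y)(y+t)(\bar y+t)(\Phi(y)+\Phi(\bar y))}{(y-\bar y)^2}
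\]
takes a rational value at each such $y$.

The degree of $\Psi\in\mathbb Q(y)$ is bounded by an absolute constant. It is not a constant function, since $\Psi(1)=0$ and $\Psi(\infty)=-t(2r+1)$. So these $y$ have absolutely bounded degree over $\mathbb Q$. There are at least $r-4$ of them, and they are non-zero roots of $y^{r+2}(W(y)-W(q/y))$. This is a non-zero rational polynomial with at most eight terms. By Theorem~\ref{lenstra}, $r$ is bounded.
\end{proof}

\begin{theorem}\label{one}
For each $m\geq3$, every geometric distance-regular graph with smallest eigenvalue $-m$, $D\geq3$, $c_2=1$ and sufficiently large valency has $m=5$ and is as in item (3) of the introduction.
\end{theorem}
\begin{proof}
By Proposition~\ref{notplus2} and Lemma~\ref{null}, $\Lambda$ has diameter at most $r$. By (\ref{dual}), $\psi=m$, and $\Lambda$ is distance-regular with diameter $r$ and intersection array $\{tS,ts,\dots,ts;1,\dots,1\}$. Theorem~\ref{known}(viii) gives $r=2$. So $\Lambda$ is strongly regular with valency $k'$, $\lambda=m-2$ and $\mu=1$, and it has $1+k'(k'-\lambda)$ vertices.

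Put $\Delta=(\lambda-1)^2+4(k'-1)$. The multiplicities of the two non-trivial eigenvalues of $\Lambda$ differ by $k'(2+(\lambda-1)(k'-\lambda))/\sqrt\Delta$. So $\Delta$ divides the square of this numerator. Modulo $\Delta$,
\[
4k'\equiv(3-\lambda)(\lambda+1),\qquad4\big(2+(\lambda-1)(k'-\lambda)\big)\equiv-(\lambda+1)(\lambda^2-5).
\]
Hence $\Delta$ divides $(\lambda-3)^2(\lambda+1)^4(\lambda^2-5)^2$. For large $s$ this forces $\lambda=3$, that is, $m=5$. As $\mathcal I$ has girth at least $10$, the maximal cliques of $\Lambda$ correspond to the vertices of $\Gamma$. The intersection array of $\Gamma$ follows from (\ref{geo}).
\end{proof}

\section{Distance-regular graphs with large $a_1$ or $c_2$}

We can now prove the main results. Items (1)--(3) are those of the introduction.

\begin{theorem}\label{eig}
For each $m\geq2$ there is a constant $\kappa(m)$ such that every distance-regular graph with $D\geq3$, smallest eigenvalue at least $-m$ and valency at least $\kappa(m)$ is as in (1), (2) or (3).
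\end{theorem}
\begin{proof}
By Theorem~\ref{known}(iv), the graph is geometric, with smallest eigenvalue $-m'$ for an integer $2\leq m'\leq m$. If $c_2\geq2$, apply Theorem~\ref{two}. If $c_2=1$ and $m'\geq3$, apply Theorem~\ref{one}.

If $c_2=1$ and $m'=2$, then $a_1=\frac12k-1$, and the theorem of \cite{kp} quoted in the introduction applies. Line graphs of Moore graphs have bounded valency, and the only Taylor graph with $c_2=1$ is the hexagon. So the graph is as in (2).
\end{proof}

\begin{theorem}\label{main}
Let $\varepsilon>0$. Apart from finitely many graphs, every distance-regular graph $\Gamma$ with valency $k\geq3$, diameter $D\geq3$ and $\max\{a_1,c_2\}\geq\varepsilon k$ satisfies one of the following:
\begin{enumerate}
\item[(1)] $\Gamma$ is a Hamming, Johnson, Grassmann or bilinear forms graph;
\item[(2)] $\Gamma$ is the flag graph of a generalized $D$-gon of order $(s,s)$;
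\item[(3)] $\Gamma$ is the intersection graph of the maximal cliques of a strongly regular graph with $\lambda=3$ and $\mu=1$;
\item[(4)] $D=3$, and $\Gamma$ is bipartite or antipodal;
\item[(5)] $D=4$, and $\Gamma$ is bipartite and antipodal.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{known}(ix), we may assume that $k$ is large. Take an integer $m\geq\max\{2,1/\varepsilon\}$, and put $\delta=\varepsilon/(m+1)^2$. If $c_2\geq\delta k$, then Theorem~\ref{known}(vii) gives (4) or (5).

Otherwise $a_1\geq\varepsilon k>(m+1)^2c_2$ and $ma_1\geq k$, so Theorem~\ref{known}(v) applies. If $N$ is the incidence matrix of the resulting cliques, then $A+mI-NN^T$ is diagonal with non-negative entries. Hence $\theta_D\geq-m$, and Theorem~\ref{eig} applies.
\end{proof}

\begin{corollary}\label{diam}
The diameter of a distance-regular graph with valency at least three and smallest eigenvalue at least $-m$ is bounded by a function of $m$.
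\end{corollary}
\begin{proof}
By Theorem~\ref{eig} and Theorem~\ref{known}(ix), we need only consider (1)--(3). The graphs in (1) have $D\leq-\theta_D$, those in (2) have $D\leq6$ by the Feit--Higman theorem, and those in (3) have $D=3$.
\end{proof}

\noindent\textbf{Remark 1.} For small $\varepsilon$, each of (1), (2), (4) and (5) contributes infinitely many graphs. The graphs in (1) and (2) have $a_1\geq k/(-\theta_D)-1$, and they have unbounded valency for suitable fixed $\theta_D$. Examples for (4) and (5) are the Taylor graphs and the Hadamard graphs.

\medskip\noindent\textbf{Remark 2.} The graphs in (3) have $a_1=\frac15k-1$ and $c_2=1$, so this item can be omitted when $\varepsilon\geq\frac15$. A strongly regular graph with $\lambda=3$ and $\mu=1$ has parameters $(16u^4-12u^2+1,4u^2,3,1)$ for an integer $u$, and the multiplicities are integral for every $u$ (cf.\ \cite{elz}). Any such graph gives a distance-regular graph as in (3), with $s=u^2-1$ (cf.\ \cite{df}). So item (3) can be deleted from Theorems~\ref{eig} and~\ref{main} for all $m$ and $\varepsilon$ if and only if the following question has a positive answer.

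\medskip\noindent\textbf{Question.} Are there only finitely many strongly regular graphs with $\lambda=3$ and $\mu=1$?

\end{document}
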